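# $L^2$-torsion, amenable subgroups and measure equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wegner proved that the $L^2$-torsion of a finite aspherical complex vanishes if its fundamental group has semi-integral determinant and a non-trivial elementary amenable subnormal subgroup. We weaken the normality hypothesis, and for sofic groups we remove the word "elementary". We also prove that $L^2$-torsion is proportional under every measure equivalence that satisfies the measure-theoretic determinant condition. Finally, we bound $L^2$-torsion by the stable integral simplicial volume. The main tool is an invariant of finitely presented modules that plays the role of $\log|\mathrm{tors}|$.

## 1. Introduction

Let $X$ be a finite connected CW-complex with fundamental group $G$, and let $c_n$ be the cellular differentials of $\widetilde X$. If $\widetilde X$ is $L^2$-acyclic and the Fuglede–Kadison determinants $\det c_n$ are non-zero, the $L^2$-torsion is
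$$\rho^{(2)}(\widetilde X)=-\sum_n(-1)^n\log\det c_n .$$

The group $G$ has *semi-integral determinant* if every matrix over $\mathbb ZG$ has determinant at least $1$. Following [LSW], a measure-preserving countable equivalence relation $\mathcal R$ satisfies *MDC* if the same holds for its integral groupoid ring $\mathbb Z\mathcal R$, recalled in §4. An action satisfies MDC if its orbit relation does.

By a *free action* we mean an essentially free, measure-preserving action on a standard probability space. A group with a free action satisfying MDC has semi-integral determinant. Every sofic group has such an action, namely a Bernoulli shift [EL].

### Previous results

* Wegner [We] assumes that $X$ is aspherical and that $G$ has a non-trivial elementary amenable subnormal subgroup. He proves that $\widetilde X$ is $L^2$-acyclic, that its Novikov–Shubin invariants are positive, and that $\rho^{(2)}(\widetilde X)=0$ if $G$ has semi-integral determinant.
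* Li and Thom [LT] proved $\rho^{(2)}(\widetilde X)=0$ for aspherical $X$ when $G$ itself is infinite amenable. The case of an infinite amenable *normal subgroup* is listed as open in [KKL, §9.1]. The combination formula of Hughes and Lück [HuL] requires finite classifying spaces for the stabilisers, so it does not cover this case.
* For $L^2$-Betti numbers, vanishing is known for amenable normal subgroups [CG] and under weaker normality conditions [BFS].
* Lück, Sauer and Wegner conjectured that $L^2$-torsion is proportional under measure equivalence [LSW, Conjecture 1.2]. Assuming MDC, they proved this for *uniform* measure equivalence [LSW, Theorem 1.10].
* Integral versions of simplicial volume are known to bound $L^2$-Betti numbers and torsion homology growth; see [Sch], [LLMSU].

### New results

**Theorem A.** *Let $X$ be a finite aspherical CW-complex of dimension $d$. Suppose that $G=\pi_1(X)$ has an amenable subgroup $A$ such that any $d+1$ conjugates of $A$ have non-trivial intersection. Then $\widetilde X$ is $L^2$-acyclic, and the following hold.*

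1. *If $G$ is sofic, or more generally has a free action satisfying MDC, then $\rho^{(2)}(\widetilde X)=0$.*
2. *If $A$ is elementary amenable, then all Novikov–Shubin invariants of $\widetilde X$ are positive, and $\rho^{(2)}(\widetilde X)=0$ as soon as $G$ has semi-integral determinant.*

No finiteness condition is imposed on $A$. The hypothesis holds if $A\ne1$ is normal or commensurated.

It also holds if $G$ has a non-trivial (elementary) amenable subnormal subgroup. Indeed, the product of all normal (elementary) amenable subgroups of a group is characteristic and (elementary) amenable, so induction along the series produces a normal one. Thus (2) contains Wegner's theorem, and (1) settles the open case above for sofic groups.

Free actions $G_i\curvearrowright(\Omega_i,\mu_i)$, $i=1,2$, are *weakly orbit equivalent with index* $\kappa$ if there are Borel sets $Y_i\subset\Omega_i$ with the following properties. Each $Y_i$ meets almost every orbit, the restricted orbit relations with their normalised measures are isomorphic, and $\kappa=\mu_1(Y_1)/\mu_2(Y_2)$. Two groups are measure equivalent with index $\kappa$ exactly when they have such actions [LSW, Theorem 2.3].

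**Theorem B.** *Let $X_1,X_2$ be finite aspherical CW-complexes with fundamental groups $G_1,G_2$, and let $\widetilde X_1$ be $L^2$-acyclic. Suppose that $G_1,G_2$ have free actions that are weakly orbit equivalent with index $\kappa$, and that the action of $G_1$ satisfies MDC. Then*
$$\rho^{(2)}(\widetilde X_1)=\kappa\,\rho^{(2)}(\widetilde X_2).$$

This removes the uniformity assumption from the theorem of Lück, Sauer and Wegner.

For a closed oriented manifold $M$, let $\|M\|_{\mathbb Z}$ be the least $\ell^1$-norm of an integral singular fundamental cycle. Let $\|M\|^\infty_{\mathbb Z}$ be the infimum of $\|M'\|_{\mathbb Z}/\deg(M'\to M)$ over connected finite covers. For an action of $\pi_1(M)$ on $\Omega$, let $|M|^\Omega$ be the infimum of $\sum_j\int|f_j|$ over fundamental cycles $\sum_j f_j\otimes\sigma_j$ with twisted coefficients in $L^\infty(\Omega,\mathbb Z)$.

**Theorem C.** *Let $M$ be a closed connected oriented triangulated $d$-manifold. Suppose that $\widetilde M$ is $L^2$-acyclic and $\pi_1(M)$ has semi-integral determinant. Then*
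$$|\rho^{(2)}(\widetilde M)|\le 2^d\log(d+2)\,\|M\|_{\mathbb Z}^\infty .$$
*The same bound holds with $|M|^\Omega$ in place of $\|M\|^\infty_{\mathbb Z}$, for every free action satisfying MDC.*

Wegner's paper was motivated by Lück's conjecture that the $L^2$-torsion of a closed aspherical manifold with zero simplicial volume vanishes. Theorem C proves an integral version of it, as well as the following case of the conjecture itself.

**Corollary D.** *Let $M$ be a closed connected oriented smooth aspherical $d$-manifold with sofic fundamental group. If $M$ has an amenable open cover of multiplicity at most $d$, then $\rho^{(2)}(\widetilde M)=0$.*

### Scope

The determinant hypotheses are not automatic: the preprint [OAI] gives a group without semi-integral determinant. For non-elementary $A$, I need MDC for one action, which is a priori stronger than Wegner's hypothesis on $G$, and I do not prove positivity of the Novikov–Shubin invariants. I know no non-elementary amenable group of finite cohomological dimension. Like [LT], Theorem A(1) does not depend on whether such groups exist.

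## 2. Determinants

Let $\mathcal N$ be a von Neumann algebra with a faithful normal finite trace. All Hilbert $\mathcal N$-modules below have finite dimension. For a morphism $f$, let $I(f)$ be the closure of its image, let $\operatorname{rk}f=\dim I(f)$, and let $F_f$ be its spectral density function. Put
$$\ell(f)=\log\det f=\int_{0^+}^\infty\log\lambda\,dF_f(\lambda)\in[-\infty,\infty).$$

We have $I(f^*)=(\ker f)^\perp$ and $\operatorname{rk}f^*=\operatorname{rk}f$. Between modules of equal dimension, a morphism that is injective or has dense image is a weak isomorphism. We use the following standard facts [Lü, Theorem 3.14 and Lemma 3.15]; see also [LSW, §2.3].

**(D1)** $\ell(f^*)=\ell(f)=\frac12\ell(ff^*)$, and $\ell$ is additive on direct sums. Moreover, $\ell(f)$ depends only on the induced weak isomorphism $I(f^*)\to I(f)$.

**(D2)** If $f$ has dense image and $g$ is injective, then $\ell(gf)=\ell(g)+\ell(f)$.

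**(D3)** A block triangular morphism with weak isomorphisms $f_i$ on the diagonal is a weak isomorphism, and its $\ell$ equals $\sum\ell(f_i)$.

We need two further estimates.

**(D4)** *If $\sup\|f_j\|<\infty$ and $\operatorname{rk}(f_j-f)\to0$, then $\limsup\ell(f_j)\le\ell(f)$.*

Indeed, the min-max principle gives $|F_{f_j}-F_f|\le\operatorname{rk}(f_j-f)$ everywhere, including at $0$. For a common norm bound $L$, apply Fatou's lemma to
$$\ell(f_j)=\operatorname{rk}f_j\cdot\log L-\int_0^L\bigl(F_{f_j}(\lambda)-F_{f_j}(0)\bigr)\frac{d\lambda}{\lambda}.$$

**(D5)** *If $f\colon P\to Q$ satisfies $\operatorname{tr}(f^*f)\le(n+1)^2\dim P$, then $\ell(f)\le\log(n+2)\dim P$.*

This follows from $\ell(f)\le\frac12\operatorname{tr}\log(1+f^*f)$ and Jensen's inequality.

Now let $R\subset\mathcal N$ be a unital subring closed under $*$. A *standard module* is a left module $R^np$, where $p\in M_n(R)$ is a projection. Its Hilbert completion is $L^2(\mathcal N)^np$. An *integral map* is an $R$-linear map between standard modules. It extends to the completions, and its adjoint is again integral.

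**Convention.** Kernels, ranks, dimensions and $I(\cdot)$ refer to the completions. The symbol $\operatorname{coker}$ always means the algebraic cokernel over $R$.

A complex $C$ is *dominated* by $D$ if there are $R$-chain maps $i\colon C\to D$ and $r\colon D\to C$ with $ri\simeq1$. For complexes of standard modules, the reduced $L^2$-homology of $C$ is then a retract of that of $D$. Hence
$$b_n^{(2)}(C)\le\dim D_n. \tag{2.1}$$

## 3. The size of the torsion of a module

In this section we assume that **$\ell(a)\ge0$ for every integral map $a$.**

For integral maps $a\colon P\to Q$ and $z\colon Q\to P$, let $z_a\colon I(a)\to I(a^*)$ be the restriction of $z$ followed by orthogonal projection. Call $z$ a *test map* for $a$ if $z_a$ is injective, or equivalently if $az$ is injective on $I(a)$. In that case put
$$\langle a,z\rangle=\ell(a)+\ell(z_a)=\ell\bigl(az|_{I(a)}\bigr).$$
Write $c^{[N]}=(c\oplus c^*)^{\oplus N}$.

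**Definition.** For an integral map $c$, let
$$\tau(c)=\inf\frac1{2N}\bigl\langle c^{[N]}\oplus e,\ z\bigr\rangle .$$
The infimum is over all $N\ge1$, all integral maps $e$, and all test maps $z$ for $c^{[N]}\oplus e$.

For $R=\mathbb Z$ one finds $\tau(c)=\log|\operatorname{tors}\operatorname{coker}c|$. This motivates the definition but is not used.

**Lemma 3.1.**

1. $0\le\tau(c)\le\ell(c)$.
2. *If $\alpha,\beta$ are integral and $\operatorname{rk}(\alpha c\beta)=\operatorname{rk}c$, then $\tau(c)\le\tau(\alpha c\beta)$.*
3. *If $\operatorname{coker}c$ is a direct summand of $\operatorname{coker}c'\oplus P$ with $P$ standard, then $\tau(c)\le\tau(c')$.*

*Proof.* (1) If $z$ is a test map for $a$, then (D2) gives
$$0\le\ell((az)^na)=n\langle a,z\rangle+\ell(a)$$
for every $n$. Hence $\langle a,z\rangle\ge0$. The flip $(x,y)\mapsto(y,x)$ is a test map for $c\oplus c^*$ with value $2\ell(c)$.

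(2) Put $a=c^{[N]}\oplus e$ and $a'=(\alpha c\beta)^{[N]}\oplus e$. Then $a'=\alpha'a\beta'$ for integral maps $\alpha',\beta'$, and $\operatorname{rk}a'=\operatorname{rk}a$. By counting dimensions, $\alpha'$ restricts to a weak isomorphism $I(a)\to I(a')$. Its $\ell$ equals $\ell(\alpha'a)-\ell(a)$, which is finite.

Let $z$ be a test map for $a'$. On $I(a)$ we have $\alpha'\circ(a\beta'z\alpha')=(a'z)\circ\alpha'$. So $\beta'z\alpha'$ is a test map for $a$, and by (D2) it has the same value as $z$.

(3) The definition and the flip give $\tau(c)\le\tau(c\oplus e)\le\tau(c)+\ell(e)$. Thus adding an identity or a zero map does not change $\tau$. By (2), neither does composing with isomorphisms. Two maps with the same algebraic image factor through each other, so by (2) they also have the same $\tau$.

We now use Fitting's classical argument to show that $\tau(c)$ depends only on $\operatorname{coker}c$. Let $c\colon P_1\to P_0$ and $c'\colon Q_1\to Q_0$ present the same module $W$. Lift the identity of $W$ to $f\colon P_0\to Q_0$ and $g\colon Q_0\to P_0$. The algebraic kernel of $P_0\oplus Q_0\to W$ is the image of each of
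$$\begin{pmatrix}1&-g\\0&1\end{pmatrix}(c\oplus1),\qquad\begin{pmatrix}1&0\\-f&1\end{pmatrix}(1\oplus c').$$
Hence $\tau(c)=\tau(c')$.

In the situation of (3), a complement of $\operatorname{coker}c$ is finitely presented, so it is $\operatorname{coker}e$ for some $e$. Then $\tau(c)\le\tau(c\oplus e)=\tau(c'\oplus(0\to P))=\tau(c')$. ∎

The next identity links $\tau$ to $L^2$-torsion.

**Proposition 3.2.** *Let $b,c\colon P\to P$ be integral, with $I(c)=\ker b$ and $I(b)=\ker c$. Then*
$$\tau(c)-\tau(b)=\ell(c)-\ell(b).$$

*Proof.* The hypothesis says that there are orthogonal decompositions
$$P=I(c)\oplus I(b^*)=I(b)\oplus I(c^*).$$
Let $e\colon E\to E'$ be integral and let $z$ be a test map for $c\oplus e$. Put $a=b\oplus1_P\oplus e$, and define
$$z'\colon P\oplus P\oplus E'\to P\oplus(P\oplus E),\qquad z'(v,x,y)=\bigl(x,\ (v,0)+z(x,y)\bigr).$$

The compression $z'_a$ maps $I(b)\oplus P\oplus I(e)$ to $I(b^*)\oplus P\oplus I(e^*)$. Split the middle summand by the first decomposition in the source and by the second in the target. Order the pieces as
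$$I(b),\quad I(c)\oplus I(e),\quad I(b^*)\qquad\text{in the source,}$$
$$I(b),\quad I(c^*)\oplus I(e^*),\quad I(b^*)\qquad\text{in the target.}$$
Then $z'_a$ is upper triangular with diagonal $1,\ z_{c\oplus e},\ 1$. By (D3), $z'$ is a test map and
$$\langle b\oplus1\oplus e,z'\rangle=\langle c\oplus e,z\rangle-\ell(c)+\ell(b).$$

The hypothesis also holds for the pair $(b^*,c^*)$, hence for $(b^{[N]},c^{[N]})$. Applying the last formula to these pairs gives $\tau(b)\le\tau(c)-\ell(c)+\ell(b)$. Now exchange $b$ and $c$. ∎

Call a finite complex $C$ *homogeneous* if all its chain modules are finite direct sums of copies of one standard module. Write $c_{\rm odd}\colon C_{\rm odd}\to C_{\rm ev}$ and $c_{\rm ev}\colon C_{\rm ev}\to C_{\rm odd}$ for the two parts of the differential.

If $C$ is homogeneous and $L^2$-acyclic, then $C_{\rm odd}$ and $C_{\rm ev}$ have equal dimension and can be identified. Proposition 3.2 gives
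$$\rho^{(2)}(C):=\ell(c_{\rm odd})-\ell(c_{\rm ev})=\tau(c_{\rm odd})-\tau(c_{\rm ev}). \tag{3.1}$$

**Theorem 3.3 (domination inequality).** *Let $C$ be a homogeneous $L^2$-acyclic complex in degrees $0,\dots,d$. Suppose that $C$ is dominated by a non-negatively graded complex $(D,\partial)$ of standard modules. Then*
$$-\sum_{n\le d,\ n\text{ even}}\ell(\partial_n)\ \le\ \rho^{(2)}(C)\ \le\sum_{n\le d,\ n\text{ odd}}\ell(\partial_n).$$

The complex $D$ need not be $L^2$-acyclic, and the norms of the chain maps and the homotopy do not enter.

*Proof.* We may discard the $D_n$ with $n>d$. Write $1=ri+hc+ch$. The maps
$$\operatorname{coker}c_{\rm odd}\xrightarrow{(i,\,c_{\rm ev})}\operatorname{coker}\partial_{\rm odd}\oplus C_{\rm odd}\xrightarrow{(r,\,h)}\operatorname{coker}c_{\rm odd}$$
compose to the identity. By Lemma 3.1,
$$0\le\tau(c_{\rm odd})\le\tau(\partial_{\rm odd})\le\ell(\partial_{\rm odd}).$$
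The same holds for the even parts. Apply (3.1). ∎

## 4. Amenable subgroups: proof of Theorem A(1)

### Modules over an equivalence relation

Let $\mathcal R$ be a measure-preserving countable Borel equivalence relation on a standard finite measure space $(\Omega,\mu)$. We ignore null sets. The ring $R=\mathbb Z\mathcal R$ consists of the bounded Borel functions $\mathcal R\to\mathbb Z$ with boundedly many non-zero entries in each row and column. The product is matrix multiplication, and $\operatorname{tr}a=\int a(x,x)\,d\mu$. It is a $*$-subring of the von Neumann algebra of $\mathcal R$.

An *$\mathcal R$-set* is a standard Borel space $S$ with a Borel map $\pi\colon S\to\Omega$ whose fibres have bounded finite size. It carries the measure
$$\nu(S')=\int\#(S'\cap\pi^{-1}x)\,d\mu(x).$$
Writing $S$ as a finite disjoint union of copies of Borel sets $B_i\subset\Omega$, we obtain a standard module $\mathbb Z[S]=\bigoplus R1_{B_i}$ of dimension $\nu(S)$. A Borel subset of $S$ defines a *coordinate projection* of $\mathbb Z[S]$.

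A *locally finite map* from $S$ to $T$ assigns to each $s\in S$, in a Borel way, a finite integer combination $\sum_t a(s,t)\,t$ of points of $T$ lying over the class of $\pi(s)$. Such maps can be composed.

The integral maps $\mathbb Z[S]\to\mathbb Z[T]$ are exactly the locally finite maps with bounded entries and boundedly many non-zero entries in each row and column. For these,
$$\operatorname{tr}(a^*a)=\int\sum_t a(s,t)^2\,d\nu(s).$$

### Collapsing along an amenable subgroup

The use of small dominating complexes goes back to work on homology growth [Sa], [LLMSU]. The collapsing map below is a variant of the Rokhlin chain map of [LMS].

Fix a free action $G\curvearrowright\Omega$ with orbit relation $\mathcal R$. Put $C=R\otimes_{\mathbb ZG}C_*(\widetilde X)$. The inclusion $\mathbb ZG\subset R$ preserves the trace, so $C$ has the same $L^2$-Betti numbers and determinants as $\widetilde X$.

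**Proposition 4.1.** *Under the hypothesis of Theorem A, for every $\varepsilon>0$ the complex $C$ is dominated by a complex $(D,\partial)$ of standard modules with*
$$\dim D_n\le\varepsilon,\qquad\ell(\partial_n)\le\varepsilon\log(n+2)\qquad(0\le n\le d).$$

*Proof.* Let $B_n=\mathbb Z[G^{n+1}]$ be the standard resolution. For a finite symmetric set $E\subset G$ containing $1$, let $B(E)$ be the subcomplex spanned by the tuples with all $g_i^{-1}g_j\in E$. Since $X$ is aspherical, there are $\mathbb ZG$-chain maps $\iota\colon C_*(\widetilde X)\to B$ and $r\colon B\to C_*(\widetilde X)$ with $r\iota\simeq1$. Fix $E$ such that $B(E)$ contains the image of $\iota$.

We have $R\otimes_{\mathbb ZG}B_n(E)=\mathbb Z[\Sigma_n(E)]$, with the simplicial boundary, where
$$\Sigma_n(E)=\{(x_0,\dots,x_n)\in\Omega^{n+1}: x_j\in Ex_i\text{ for all }i,j\}$$
is an $\mathcal R$-set via $x_0$.

Let $\varphi\colon\Omega\to\Omega$ be any Borel map with $\varphi(x)\in Fx$ for some finite $F\subset G$. For sufficiently large $E'$, applying $\varphi$ to all vertices gives an integral chain map $\varphi_*\colon\mathbb Z[\Sigma(E)]\to\mathbb Z[\Sigma(E')]$. It is homotopic to the inclusion through the integral prism operator
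$$(x_0,\dots,x_n)\mapsto\sum_j(-1)^j(x_0,\dots,x_j,\varphi x_j,\dots,\varphi x_n).$$
Hence $r\varphi_*\iota\simeq1$, and $C$ is dominated by the subcomplex $D_n=\mathbb Z[\varphi\Sigma_n(E)]$. An $n$-simplex has $n+1$ faces, so (D5) gives $\ell(\partial_n)\le\log(n+2)\dim D_n$. It remains to choose $\varphi$ so that $\nu(\varphi\Sigma_n(E))$ is small for $n\le d$.

The set $\Sigma_n(E)$ is a union of at most $|E|^n$ sets $\{(g_0x,\dots,g_nx):x\in\Omega\}$, indexed by *types* $\mathbf g=(g_0,\dots,g_n)$ with $g_0=1$. Fix $m\ge1$. Since $G$ is torsion-free, the group $\bigcap_i g_i^{-1}Ag_i$ is infinite when $n\le d$. Choose an $m$-element subset $K_{\mathbf g}$ of it. Let $L\subset A$ be the finite union of the sets $g_iK_{\mathbf g}g_i^{-1}$, over all $i$ and all types with $n\le d$.

By Ornstein and Weiss [OW], the orbit relation of $A$ is an increasing union of Borel subrelations with finite classes. Take a late member of this union, and let $\varphi(x)$ be a Borel choice of representative of the class of $x$. Then take a large finite $F\ni1$, and redefine $\varphi(x)=x$ wherever $\varphi(x)\notin Fx$. In this way we can arrange that $\varphi(ax)=\varphi(x)$ for all $a\in L$, for all $x$ outside a set of measure at most $1/((d+1)m)$.

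Fix a type $\mathbf g$ and put $\psi(x)=(\varphi(g_0x),\dots,\varphi(g_nx))$. On each piece of a finite partition of $\Omega$, the map $\psi$ is a measure-preserving injection. Therefore
$$\mu(U)=\int\#(U\cap\psi^{-1}s)\,d\nu(s)\qquad\text{for Borel }U\subset\Omega. \tag{4.1}$$

Since $g_ikx=(g_ikg_i^{-1})g_ix$, there is a set $\Omega_0$ of measure at least $1-1/m$ such that $\psi(kx)=\psi(x)$ for all $x\in\Omega_0$ and $k\in K_{\mathbf g}$. By freeness, every point of $\psi(\Omega_0)$ has at least $m$ preimages in $\Omega$. So (4.1) gives
$$\nu(\psi\Omega_0)\le1/m,\qquad\nu(\psi(\Omega\setminus\Omega_0))\le1/m.$$
Summing over the types gives $\dim D_n\le2|E|^n/m$. The set $E$ does not depend on $m$, so the proposition follows. ∎

Proposition 4.1 needs no determinant hypothesis. Together with (2.1) it shows that $\widetilde X$ is $L^2$-acyclic. If the action satisfies MDC, Theorem 3.3 gives $|\rho^{(2)}(\widetilde X)|\le\varepsilon(d+1)\log(d+2)$ for every $\varepsilon>0$. This proves Theorem A(1). ∎

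## 5. Proof of Theorem A(2)

As in [We], we invert elements $1-g$, but we need no Ore condition. Let $\Lambda$ be the ring of operators affiliated with $\mathcal NG$ that is generated by $\mathbb ZG$ and the elements $(1-g)^{-1}$, $g\ne1$.

Each $g\neq 1$ has infinite order, so its spectral measure is Haar measure on the circle. Thus $(1-g)^{-1}\in L^p(\mathcal NG)$ for $p<1$. By Hölder's inequality [FK], $\bigcup_{p>0}L^p(\mathcal NG)$ is a ring, and it therefore contains $\Lambda$.

Call a subgroup $H\le G$ *$\Lambda$-acyclic* if $\operatorname{Tor}_n^{\mathbb ZH}(\Lambda,\mathbb Z)=0$ for all $n\ge0$. Infinite cyclic subgroups are $\Lambda$-acyclic. By the Hochschild–Serre spectral sequence, so is every subgroup that has a $\Lambda$-acyclic normal subgroup. A non-trivial elementary amenable group of finite cohomological dimension has a non-trivial abelian normal subgroup [HiL, Corollary 2]. Hence all non-trivial subgroups of conjugates of $A$ are $\Lambda$-acyclic.

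Consider the resolution of $\mathbb Z$ by the permutation modules $\mathbb Z[(G/A)^{j+1}]$. For $j\le d$ all point stabilisers are $\Lambda$-acyclic. By Shapiro's lemma, $\operatorname{Tor}^{\mathbb ZG}_*(\Lambda,-)$ vanishes on these modules. Dimension shifting gives $\operatorname{Tor}_n^{\mathbb ZG}(\Lambda,\mathbb Z)=0$ for $n\le d$.

So the finite free complex $\Lambda\otimes_{\mathbb ZG}C_*(\widetilde X)$ is acyclic, and therefore contractible. If $c$ is one of $c_n$, $c_{\rm odd}$, $c_{\rm ev}$, a contraction provides a matrix $x$ over $\Lambda$ with $cxc=c$.

The inverse of $c\colon I(c^*)\to I(c)$ is a compression of $x$, so it lies in $L^p$ for some $p>0$. Chebyshev's inequality gives $F_c(\lambda)-F_c(0)=O(\lambda^p)$. Hence the Novikov–Shubin invariants are positive.

Now let $G$ have semi-integral determinant and take $R=\mathbb ZG$. Every matrix over $\Lambda$ has the form
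$$x=x_0-x_1s^{-1}x_2,$$
where $x_0,x_1,x_2,s$ are matrices over $\mathbb ZG$, the matrix $s$ is invertible over $\Lambda$, and $\ell(s)=0$. For the generators of $\Lambda$ this holds because $\ell(1-g)=0$. The form is preserved under sums, products and the formation of matrices, by using block triangular $s$. For products, note that $s^{-1}ut^{-1}$ is a corner of $\left(\begin{smallmatrix}s&-u\\0&t\end{smallmatrix}\right)^{-1}$.

Put $z=\left(\begin{smallmatrix}x_0&x_1\\x_2&s\end{smallmatrix}\right)$. Since $cx=1$ on $I(c)$, the restriction of $(c\oplus1)z$ to $I(c\oplus1)$ equals
$$\begin{pmatrix}1&cx_1s^{-1}\\0&1\end{pmatrix}\begin{pmatrix}1&0\\x_2&s\end{pmatrix}.$$
The Fuglede–Kadison determinant extends to injective affiliated operators with integrable $\log^+|\cdot|$. The extension is multiplicative and satisfies the triangular formula [HS, §2]. So $z$ is a test map for $c\oplus1$ with value $\ell(s)=0$.

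Using $z\oplus z^*$ we get $\tau(c)=0$. By (3.1), $\rho^{(2)}(\widetilde X)=0$. ∎

## 6. Measure equivalence

In 6.1–6.4, $R=\mathbb Z\mathcal R$ satisfies MDC and all modules have the form $\mathbb Z[S]$. This restriction does not affect $\tau$: after adding zero summands, the map $e$ in its definition is a map of free modules.

Our aim is to show that $\tau$ is invariant under equivalences that are only locally finite.

**Lemma 6.1 (extensions).** *Let $F=\left(\begin{smallmatrix}c&w\\0&k\end{smallmatrix}\right)$ be integral, with $w(\ker k)\subset I(c)$. Then $\tau(F)\le\tau(c)+4\ell(k)$.*

*Proof.* Let $T$ be the target of $k$. Put $m=kk^*$ and
$$F_1=F\circ(1\oplus k^*)=\begin{pmatrix}c&wk^*\\0&m\end{pmatrix}.$$
Then $\ker F_1=\ker c\oplus\ker m$, so $\operatorname{rk}F_1=\operatorname{rk}c+\operatorname{rk}k$. The hypothesis gives $\operatorname{rk}F\le\operatorname{rk}c+\operatorname{rk}k$. So the ranks agree, and $\tau(F)\le\tau(F_1)$ by Lemma 3.1(2).

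We have $I(F_1^*)=I(c^*)\oplus I(m)$. Write $I(F_1)=I(c)\oplus L_1$ orthogonally. Projection to $T$ gives a map $\pi_1\colon L_1\to I(m)$ with dense image. The dimensions agree, so $\pi_1$ is a weak isomorphism. In these decompositions $F_1$ is triangular with diagonal entries $c$ and $u$, where $\pi_1u=m$. By (D2) and (D3),
$$\ell(F_1)+\ell(\pi_1)=\ell(c)+\ell(m). \tag{6.1}$$

Let $z$ be a test map for $a=c^{[N]}\oplus e\colon P\to Q$. Put $T'=T^{2N}$ and $m'=m^{\oplus2N}$, and regard $a_1=F_1^{[N]}\oplus e$ as a map $P\oplus T'\to Q\oplus T'$. There are orthogonal decompositions
$$I(a_1)=I(a)\oplus L,\qquad I(a_1^*)=I(a^*)\oplus L'.$$
Each of the projections $\pi\colon L\to I(m')$ and $\pi'\colon L'\to I(m')$ is a direct sum of $N$ copies of $\pi_1$ and $N$ identities.

Define $z_1\colon Q\oplus T'\oplus T'\to P\oplus T'\oplus T'$ by $z_1(x,t,t')=(zx,t',t)$, and consider its compression for $a_1\oplus m'$. Order the source as $I(m'),I(a),L$ and the target as $L',I(a^*),I(m')$. The compression is then upper triangular with diagonal $\pi'^*,z_a,\pi$. So $z_1$ is a test map, and by (6.1),
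$$\langle a_1\oplus m',z_1\rangle=2N\bigl(\ell(F_1)+\ell(m)+\ell(\pi_1)\bigr)+\ell(e)+\ell(z_a)=\langle a,z\rangle+4N\ell(m).$$
Hence $\tau(F_1)\le\tau(c)+2\ell(m)=\tau(c)+4\ell(k)$. ∎

**Lemma 6.2.** *For every Hilbert submodule $K$ of the completion of $\mathbb Z[S]$, there is a coordinate projection $y$ that is injective on $K$ and has $\operatorname{tr}y\le2\dim K$.*

*Proof.* We first show that, if $K\ne0$, some coordinate projection $q\neq0$ has $\dim\overline{qK}\ge\frac12\operatorname{tr}q$. We use the usual partition argument for Cartan subalgebras.

Let $\Pi$ be the projection onto $K$. Its matrix satisfies $\int\sum_t|\Pi(s,t)|^2d\nu(s)=\dim K<\infty$. Choose $\lambda>0$ and a set $S_0$ of positive measure on which $\lambda\le\Pi(s,s)\le1.1\lambda$. Take a refining sequence of finite Borel partitions of $S_0$ that separates points. Summing over the pieces $q$, dominated convergence gives
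$$\sum_q\operatorname{tr}\bigl((q\Pi q)^2\bigr)\longrightarrow\int_{S_0}\Pi(s,s)^2\,d\nu<2\lambda^2\nu(S_0).$$
So some piece $q\neq0$ has $\operatorname{tr}((q\Pi q)^2)\le2\lambda^2\operatorname{tr}q$. Also $\operatorname{tr}(q\Pi q)\ge\lambda\operatorname{tr}q$. By Cauchy–Schwarz, $\operatorname{rk}(q\Pi q)\ge\frac12\operatorname{tr}q$, which proves the claim.

The condition $\operatorname{tr}y\le2\dim\overline{yK}$ passes to increasing suprema. Choose a maximal coordinate projection $y$ satisfying it. Suppose that $K'=K\cap\ker y\ne0$, and apply the claim to $K'$. The resulting $q$ is orthogonal to $y$, because the diagonal of the projection onto $K'$ vanishes on $y$. Moreover,
$$\dim\overline{(y+q)K}=\dim\overline{yK}+\dim\overline{qK'}.$$
This contradicts maximality. ∎

**Lemma 6.3 (semicontinuity).** *If $c_j,c$ are integral, $\sup\|c_j\|<\infty$ and $\operatorname{rk}(c_j-c)\to0$, then $\limsup\tau(c_j)\le\tau(c)$.*

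*Proof.* Let $z$ be a test map for $a=c^{[N]}\oplus e\colon P\to Q$, and put $a_j=c_j^{[N]}\oplus e$. The closure of $a(\ker(a-a_j))$ has codimension at most $\operatorname{rk}(a-a_j)$ in both $I(a)$ and $I(a_j)$. So the projections onto $I(a_j)$ converge in rank to the projection onto $I(a)$. The same holds for the adjoints.

Extend all compressions by zero. Then $z_{a_j}\to z_a$ in rank. Consequently the kernel $K_j\subset I(a_j)$ of $z_{a_j}$ and the kernel $K_j'\subset I(a_j^*)$ of its adjoint have dimensions tending to $0$. Lemma 6.2 gives coordinate projections $y_j$ on $Q$ and $y_j'$ on $P$, injective on $K_j$ and $K'_j$ respectively, with traces tending to $0$.

Put $b_j=a_j\oplus a_j^*$ and
$$z_j\colon Q\oplus P\to P\oplus Q,\qquad z_j(\xi,\eta)=(z\xi+y_j'\eta,\ z^*\eta-y_j\xi).$$
Suppose that $(\xi,\eta)\in I(a_j)\oplus I(a_j^*)$ is killed by the compression $(z_j)_{b_j}$. Take the inner product of the first component with $\eta$ and of the second with $\xi$. This shows that the inner product of $z\xi$ and $\eta$ equals both $-\|y_j'\eta\|^2$ and $\|y_j\xi\|^2$. Hence $y_j\xi=0$ and $y_j'\eta=0$. It follows that $\xi\in K_j$ and $\eta\in K_j'$, so $\xi=\eta=0$. Thus $z_j$ is a test map for $b_j$.

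We have $b_j\to a\oplus a^*$ and $(z_j)_{b_j}\to z_a\oplus(z_a)^*$ in rank, with bounded norms. By (D4), $\limsup\langle b_j,z_j\rangle\le2\langle a,z\rangle$. Up to reordering, $b_j=c_j^{[2N]}\oplus e\oplus e^*$. Hence $\limsup\tau(c_j)\le\langle a,z\rangle/2N$. ∎

**Proposition 6.4.** *Let $c\colon P_1\to P_0$ and $c'\colon Q_1\to Q_0$ be integral. Suppose there are locally finite maps $\alpha_i\colon P_i\to Q_i$ and $\beta_i\colon Q_i\to P_i$ for $i=0,1$, and $h\colon P_0\to P_1$, with*
$$\alpha_0c=c'\alpha_1,\qquad\beta_0c'=c\beta_1,\qquad\beta_0\alpha_0=1-ch.$$
*Then $\tau(c)\le\tau(c')$.*

*Proof.* We truncate the maps, in the spirit of [Ga]. By [FM], $\mathcal R$ is the union of the graphs of automorphisms $\gamma_1,\gamma_2,\dots$. Given a locally finite map, consider those $s$ whose image has coefficients bounded by $j$ and lies over $\{\gamma_1\pi(s),\dots,\gamma_j\pi(s)\}$. The map is integral on this set, and these sets exhaust the source as $j\to\infty$. They still exhaust it if we also require the image to lie in the $j$-th member of a given exhaustion of the target.

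We can therefore choose, in the following order, increasing sequences of coordinate projections with supremum $1$:

* $r_j$ on $Q_0$, with $\beta_0r_j$ integral;
* $r_j'$ on $Q_1$, with $\beta_1r_j'$ integral and $c'r_j'=r_jc'r_j'$;
* $p_j$ on $P_0$, with $hp_j$ and $\alpha_0p_j=r_j\alpha_0p_j$ integral;
* $p_j'$ on $P_1$, with $\alpha_1p_j'=r_j'\alpha_1p_j'$ integral and $cp_j'=p_jcp_j'$.

Fix $n$, and put $p=p_n$, $p'=p_n'$, $q=1-p$, $q'=1-p'$. Define the integral map
$$F=\begin{pmatrix}c'&w\\0&k\end{pmatrix}\colon Q_1\oplus q'P_1\to Q_0\oplus qP_0,\qquad w=\alpha_0pcq',\quad k=qcq'.$$

*Step 1: $\tau(F)\le\tau(c')+4\operatorname{tr}(q')\log^+\|c\|$.* Let $\xi\in\ker k$ satisfy $\xi=p_j'\xi$ for some $j\ge n$. Then $c\xi=pc\xi$, so
$$w\xi=(\alpha_0p_j)\,cp_j'\xi=c'(\alpha_1p_j')\xi\in I(c').$$
Such vectors are dense in $\ker k$, because $\operatorname{tr}(1-p_j')\to0$. So Lemma 6.1 applies. Finally, $\ell(k)\le\operatorname{tr}(q')\log^+\|c\|$.

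*Step 2: $\tau(c)\le\tau(F)$.* For $j\ge n$ put $F_j=F\circ(r_j'\oplus1)$. Define integral maps
$$U_0=\binom{\alpha_0p}{q},\qquad U_1=\binom{\alpha_1p'}{q'},\qquad V=(\beta_0r_j,\ q)\colon Q_0\oplus qP_0\to P_0.$$
The properties of the projections give
$$F_jU_1=U_0c,\qquad VF_j=c\circ(\beta_1r_j',\ q'-hpcq'),\qquad VU_0=1-chp.$$
Thus $U_0$ and $V$ exhibit $\operatorname{coker}c$ as a direct summand of $\operatorname{coker}F_j$. By Lemma 3.1(3), $\tau(c)\le\tau(F_j)$. Since $n$ is fixed, we have $\|F_j\|\le\|F\|$ and $F_j\to F$ in rank. Lemma 6.3 gives $\tau(c)\le\tau(F)$.

Combine the two steps and let $n\to\infty$. ∎

**Proof of Theorem B.** Glue $(\Omega_1,\mu_1)$ and $(\Omega_2,\kappa\mu_2)$ along the given isomorphism $Y_1\cong Y_2$. On the resulting finite measure space $\Omega$, the orbit relations $\mathcal R_1,\mathcal R_2$ generate a measure-preserving relation $\mathcal R$. Each $\Omega_i$ meets every class, and $\mathcal R|_{\Omega_i}=\mathcal R_i$.

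We check that $\mathcal R$ satisfies MDC. Partition $\Omega$ into countably many pieces, each of which is mapped into $\Omega_1$ by a partial isomorphism of $\mathcal R$. Let $W_j$ be the union of the first $j$ pieces. For a matrix $a$ over $R=\mathbb Z\mathcal R$, the matrix $1_{W_j}a1_{W_j}$ is conjugate, by a partial isometry, to a matrix over $\mathbb Z\mathcal R_1$. So its $\ell$ is non-negative, and (D4) gives $\ell(a)\ge0$.

In particular, $G_2$ has semi-integral determinant. By Gaboriau's proportionality theorem [Ga], $\widetilde X_2$ is $L^2$-acyclic. Put
$$C^i=R1_{\Omega_i}\otimes_{\mathbb ZG_i}C_*(\widetilde X_i),$$
with differential $c^i$. The trace of $R$ restricts to the usual trace on $\mathbb ZG_1$ and to $\kappa$ times the usual trace on $\mathbb ZG_2$. So the $C^i$ are homogeneous and $L^2$-acyclic, with
$$\rho^{(2)}(C^1)=\rho^{(2)}(\widetilde X_1),\qquad\rho^{(2)}(C^2)=\kappa\,\rho^{(2)}(\widetilde X_2).$$

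The module $C_n^i$ comes from the $\mathcal R$-set $\Omega_i\times\{n\text{-cells of }X_i\}$. Every class of $\mathcal R$ meets $\Omega_i$ in a single free $G_i$-orbit. Hence the finite chains of $C^i$ over a class form a copy of $C_*(\widetilde X_i)$, which is a resolution of $\mathbb Z$.

Now run the usual inductive construction of comparison maps and homotopies between resolutions. At each step we must choose, for every basis element, a finite chain over its class with prescribed boundary or augmentation. The possible choices form a Borel set with non-empty countable sections, so the Lusin–Novikov theorem provides a Borel choice. We obtain locally finite chain maps $f\colon C^1\to C^2$ and $g\colon C^2\to C^1$, and a locally finite $h$ with $1=gf+hc^1+c^1h$.

Apply Proposition 6.4 to
$$c=c^1_{\rm odd},\qquad c'=\binom{c^2_{\rm odd}}{0}\colon C^2_{\rm odd}\to C^2_{\rm ev}\oplus C^1_{\rm odd},$$
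with $\alpha_0=\binom{f}{c^1_{\rm ev}}$, $\beta_0=(g,h)$, $\alpha_1=f$ and $\beta_1=g$. This gives $\tau(c^1_{\rm odd})\le\tau(c^2_{\rm odd})$. By symmetry equality holds, and the same argument applies to the even parts. By (3.1), $\rho^{(2)}(C^1)=\rho^{(2)}(C^2)$. ∎

## 7. Integral simplicial volume

**Proof of Theorem C.** We factor Poincaré duality through a small complex. This is the idea behind the corresponding estimates for $L^2$-Betti numbers and homology growth in [Sch] and [LLMSU].

Let $G=\pi_1(M)$. Let $\Omega$ be either a point or a free action satisfying MDC, and put $R=L^\infty(\Omega,\mathbb Z)\rtimes G$. In both cases the standing assumption of §3 holds. Let $S_*$ be the singular chain complex of $\widetilde M$, and let
$$\zeta=\sum_j f_j\otimes\sigma_j\in L^\infty(\Omega,\mathbb Z)\otimes_{\mathbb ZG}S_d$$
be a fundamental cycle. Put $B_j=\operatorname{supp}f_j$ and $|\zeta|=\sum_j\int|f_j|$. The $f_j$ are integer-valued, so $\sum_j\mu(B_j)\le|\zeta|$.

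Let $D\subset R\otimes_{\mathbb ZG}S_*$ be the subcomplex generated by the elements $1_{B_j}\otimes\sigma$, where $\sigma$ is a face of $\sigma_j$ of any dimension. Choose representatives of the $G$-orbits of singular simplices. Since $R1_B+R1_{B'}=R1_{B\cup B'}$, each $D_n$ is a standard module $\bigoplus_\sigma R1_{B_\sigma}$, and
$$\dim D_n\le\binom{d+1}{n+1}|\zeta|. \tag{7.1}$$
The boundary of $1_B\otimes\sigma$ has squared $L^2$-norm at most $(n+1)^2\mu(B)$. So (D5) gives $\ell(\partial_n)\le\log(d+2)\dim D_n$.

Make $\operatorname{Hom}_{\mathbb ZG}(S_k,R)$ a left $R$-module by $(r\phi)(\sigma)=\phi(\sigma)r^*$. Cap product with $\zeta$ is the $R$-chain map
$$\operatorname{Hom}_{\mathbb ZG}(S_k,R)\to R\otimes_{\mathbb ZG}S_{d-k},\qquad\phi\mapsto\pm\sum_j\phi(\sigma_j|_{[0,\dots,k]})^*f_j\otimes\sigma_j|_{[k,\dots,d]}.$$
Homologous cycles give homotopic maps, and $\zeta$ is homologous to an ordinary fundamental cycle. By Poincaré duality over $\mathbb ZG$, this map is therefore a chain homotopy equivalence. Its image lies in $D$. Hence $D$ dominates $R\otimes_{\mathbb ZG}S_*$, and so also the equivalent complex $R\otimes_{\mathbb ZG}C_*(\widetilde M)$.

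The binomial coefficients in (7.1) with $n$ of a fixed parity sum to at most $2^d$. Theorem 3.3 gives
$$|\rho^{(2)}(\widetilde M)|\le2^d\log(d+2)\,|\zeta|.$$
This proves the bound for $|M|^\Omega$.

Taking $\Omega$ to be a point gives the bound with $\|M\|_{\mathbb Z}$. Apply it to all connected finite covers of $M$. Semi-integral determinant passes to subgroups, and $L^2$-torsion is multiplicative under finite covers [Lü, Theorem 3.93]. The bound with $\|M\|_{\mathbb Z}^\infty$ follows. ∎

**Proof of Corollary D.** Löh, Moraschini and Sauer proved that such a manifold satisfies $|M|^\Omega=0$ for every free action [LMS, Theorem 1.1]. By (2.1) and (7.1), $\widetilde M$ is $L^2$-acyclic. Take for $\Omega$ a Bernoulli shift, which satisfies MDC by [EL], and apply Theorem C. ∎

## References

[BFS] U. Bader, A. Furman, R. Sauer, *Weak notions of normality and vanishing up to rank in $L^2$-cohomology*, arXiv:1206.4793.

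[CG] J. Cheeger, M. Gromov, *$L_2$-cohomology and group cohomology*, Topology 25 (1986).

[EL] G. Elek, G. Lippner, *Sofic equivalence relations*, J. Funct. Anal. 258 (2010); arXiv:0906.3619.

[FK] T. Fack, H. Kosaki, *Generalized $s$-numbers of $\tau$-measurable operators*, Pacific J. Math. 123 (1986).

[FM] J. Feldman, C. Moore, *Ergodic equivalence relations, cohomology, and von Neumann algebras I, II*, Trans. Amer. Math. Soc. 234 (1977).

[Ga] D. Gaboriau, *Invariants $\ell^2$ de relations d'équivalence et de groupes*, Publ. Math. IHÉS 95 (2002).

[HS] U. Haagerup, H. Schultz, *Brown measures of unbounded operators affiliated with a finite von Neumann algebra*, Math. Scand. 100 (2007).

[HiL] J. Hillman, P. Linnell, *Elementary amenable groups of finite Hirsch length are locally-finite by virtually-solvable*, J. Austral. Math. Soc. Ser. A 52 (1992).

[HuL] S. Hughes, W. Lück, *$L^2$-torsion of automorphisms*, arXiv:2510.20959.

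[KKL] D. Kirstein, C. Kremer, W. Lück, *Some problems and conjectures about $L^2$-invariants*, arXiv:2311.17830.

[LLMSU] K. Li, C. Löh, M. Moraschini, R. Sauer, M. Uschold, *The cheap embedding principle: Dynamical upper bounds for homology growth*, arXiv:2508.01347.

[LMS] C. Löh, M. Moraschini, R. Sauer, *Amenable covers and integral foliated simplicial volume*, arXiv:2112.12223.

[LSW] W. Lück, R. Sauer, C. Wegner, *$L^2$-torsion, the measure-theoretic determinant conjecture, and uniform measure equivalence*, J. Topol. Anal. 2 (2010); arXiv:0903.2925.

[LT] H. Li, A. Thom, *Entropy, determinants, and $L^2$-torsion*, J. Amer. Math. Soc. 27 (2014).

[Lü] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory*, Springer, 2002.

[OAI] OpenAI, *A counterexample to the group-ring determinant conjecture*, preprint, September 2026, github.com/openai/math.

[OW] D. Ornstein, B. Weiss, *Ergodic theory of amenable group actions I: The Rohlin lemma*, Bull. Amer. Math. Soc. 2 (1980).

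[Sa] R. Sauer, *Volume and homology growth of aspherical manifolds*, Geom. Topol. 20 (2016).

[Sch] M. Schmidt, *$L^2$-Betti numbers of $\mathcal R$-spaces and the integral foliated simplicial volume*, PhD thesis, Münster, 2005.

[We] C. Wegner, *$L^2$-invariants of finite aspherical CW-complexes*, Manuscripta Math. 128 (2009); arXiv:0805.4150.
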